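\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{aside}[theorem]{Aside}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{On the Standard Conjecture of Hodge Type\\ and the Semisimplicity of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grothendieck's two standard conjectures together imply that Frobenius acts
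semisimply on the cohomology of a smooth projective variety over a finite
field (Kleiman 1968). We show that the conjecture of Hodge type alone implies
this. More precisely, semisimplicity is equivalent to the conjecture of Hodge
type for the classes built from hyperplane sections and graphs of Frobenius.
\end{abstract}

\tableofcontents

\bigskip
Fix a prime $p$, and let $H$ be either $l$-adic cohomology ($l\neq p$) or
crystalline cohomology. The semisimplicity conjecture of Grothendieck and Serre
predicts that, for a smooth projective variety $X$ over a finite field of
characteristic $p$, the Frobenius endomorphism acts semisimply on $H^*(X)$.

The classical route to it imitates an argument of Serre (1960) for K\"ahler
manifolds, and uses both standard conjectures (Grothendieck 1969; Kleiman 1968,
1994). The conjecture of Lefschetz type makes the star operator algebraic, and
the conjecture of Hodge type then shows that the resulting involution on
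correspondences is positive. We remove the first of these hypotheses.

\begin{theorem}\label{A}
If the standard conjecture of Hodge type holds for $H$ over
$\overline{\F}_p$, then Frobenius acts semisimply on $H^*(X)$ for every smooth
projective variety $X$ over a finite field of characteristic $p$.
\end{theorem}

For a given $X$, the hypothesis is needed only in the middle degree on the
squares of finitely many linear sections of $X$ (Theorem \ref{local}).

The second theorem identifies the part of the conjecture of Hodge type that is
responsible for semisimplicity. A \emph{Frobenius class} on a power of a
polarized variety $X$ is a rational combination of external products of powers
of the hyperplane class and of graphs of powers of Frobenius cut by
hyperplanes (see \ref{frob}).

\begin{theorem}\label{B}
The following are equivalent, where $X$ runs over the polarized smooth
projective varieties over the finite fields of characteristic $p$.
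\begin{enumerate}
\item[(a)] For all $X$, Frobenius acts semisimply on $H^*(X)$.
\item[(b)] For all $X$ and $n$, the inequality in the standard conjecture of
Hodge type holds for every nonzero primitive Frobenius class on $X^n$.
\item[(c)] For all $X$, a primitive Frobenius class of middle degree on
$X\times X$ with self-intersection $0$ is zero.
\end{enumerate}
\end{theorem}

In \S5 we deduce from the conjecture of Hodge type alone the semisimplicity
statements for singular and open varieties, for finitely generated fields of
characteristic $p$, and for local fields.

\begin{aside}
These theorems are implications between conjectures. They fall short of
proving the semisimplicity conjecture, and they give no new unconditional case
of it. Semisimplicity is known for abelian varieties (Weil) and for $K3$
surfaces (Deligne 1972). The conjecture of Hodge type is classical for
surfaces. It was proved for abelian fourfolds by Ancona (2021), and for all
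abelian varieties it follows from Milne (2002) and the Hodge conjecture for CM
abelian varieties (OpenAI 2026; see Milne 2026). We use none of these results.
\end{aside}

\begin{aside}
Semisimplicity for $X$ also follows if homological and numerical equivalence
agree on $X\times X$, for example by Jannsen (1992). That hypothesis implies
the conjecture of Lefschetz type for $X$ (Kleiman 1994), and it is not known
to follow from the conjecture of Hodge type. In characteristic zero, the Tate
conjecture implies the semisimplicity of the Galois representations (Moonen
2019).

The conjecture of Hodge type concerns only classes that are both algebraic and
primitive, and the primitive components of an algebraic class are not known to
be algebraic. The new observation here is that, in a counterexample of least
dimension, the obstruction to semisimplicity is primitive already. That it is
algebraic is the argument of Katz and Messing (1974). The implication
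(a)$\Rightarrow$(b) is modelled on the positivity of Lefschetz classes on
abelian varieties (Milne 2002).
\end{aside}

\subsection*{Notation and Conventions}

Unless we say otherwise, varieties are smooth, projective, and geometrically
connected. Cohomology and algebraic cycles are taken over an algebraic closure
of the base field. The coefficient field of $H$ is written $Q$, and Tate twists
are trivialized. A polarization of $X$ is the class $\xi\in H^2(X)$ of a very
ample divisor defined over the base field. Linear sections carry the restricted
polarization, and $X^n$ carries $\sum\pr_i^*\xi$.

\section{Statement of the conjectures}

\subsection*{Primitive classes}

Let $(X,\xi)$ be a polarized variety of dimension $d$ over $\F_q$. Write $L$
for multiplication by $\xi$ and $\langle\ ,\ \rangle$ for the Poincar\'e
pairing. The Frobenius endomorphism $\pi_X$ induces a $Q$-linear automorphism
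$\pi$ of $H^*(X)$, and
\begin{equation}\label{rel}
\pi L=qL\pi,\qquad \langle\pi x,\pi y\rangle=q^d\langle x,y\rangle .
\end{equation}
We need two theorems, due to Deligne (1974a, 1980) for $l$-adic cohomology and
to Katz and Messing (1974) for crystalline cohomology.
\begin{description}
\item[(RH)] The polynomial $f_i(t)=\det(t-\pi\mid H^i(X))$ has rational
coefficients, and its complex roots have absolute value $q^{i/2}$.
\item[(HL)] For $i\le d$, the map $L^{d-i}\colon H^i(X)\to H^{2d-i}(X)$ is
bijective.
\end{description}
For $i\le d$, put $P^i(X)=\Ker(L^{d-i+1}\mid H^i(X))$; its elements are the
\emph{primitive} classes. By (HL) and (\ref{rel}), there is a $\pi$-stable
decomposition
\begin{equation}\label{lef}
H^*(X)=\bigoplus_{i\le d}\ \bigoplus_{0\le j\le d-i}L^jP^i(X).
\end{equation}

Let $A^r(X)\subset H^{2r}(X)$ be the $\Q$-span of the classes of algebraic
cycles. The standard conjecture of Hodge type asserts the following for every
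polarized variety and every $r\le d/2$.
\begin{description}
\item[$\mathrm{Hdg}^r(X)$:] $(-1)^r\langle L^{d-2r}x,x\rangle>0$ for all
nonzero $x\in A^r(X)\cap P^{2r}(X)$.
\end{description}
The semisimplicity conjecture asserts the following for all $X$ and $i$.
\begin{description}
\item[$\mathrm{SS}^i(X)$:] $\pi$ acts semisimply on $H^i(X)$.
\end{description}
In characteristic zero, an automorphism of a vector space is semisimple if and
only if some positive power of it is. Hence $\mathrm{SS}^i(X)$ is unaffected by
a finite extension of the base field.

\begin{lemma}\label{restrict}
Let $1\le i\le d$, and let $Y$ be a smooth linear section of $X$ of dimension
$i$. Then $\mathrm{SS}^i(Y)$ implies $\mathrm{SS}^i(X)$ and
$\mathrm{SS}^{2d-i}(X)$.
\end{lemma}

\begin{proof}
Restriction $H^i(X)\to H^i(Y)$ commutes with $\pi$. It is injective because its
composite with the Gysin map is $L^{d-i}$. This gives $\mathrm{SS}^i(X)$, and
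$\mathrm{SS}^{2d-i}(X)$ then follows from (HL) and (\ref{rel}).
\end{proof}

\subsection*{Frobenius classes}

A class $c\in H^*(X\times X)$ defines the endomorphism
$x\mapsto\pr_{2*}(\pr_1^*x\cdot c)$ of $H^*(X)$, and every endomorphism arises
from exactly one class. The class $\gamma_m$ of $\pi^m$, $m\geq0$, is that of
the subvariety $\{(\pi_X^m(x),x)\}$. In particular, the class of $R(\pi)$ is
algebraic for all $R\in\Q[t]$.

\begin{definition}\label{frob}
A \emph{Frobenius class} on $X^n$ is a $\Q$-linear combination of classes
\[
\prod_{i=1}^n\pr_i^*\xi^{a_i}\cdot\prod_{s=1}^k\pr_{i_s,j_s}^*\gamma_{m_s},
\qquad a_i,\,m_s,\,k\ge0,
\]
in which the indices $i_1,j_1,\dots,i_k,j_k$ are distinct.
\end{definition}

\section{Two lemmas of linear algebra}

\subsection*{Correspondences in the middle degree}

For an endomorphism $u$ of $H^d(X)$, define $u'$ by
$\langle ux,y\rangle=\langle x,u'y\rangle$. By (\ref{rel}),
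$\pi'=q^d\pi^{-1}$.

\begin{lemma}\label{corr}
Let $u$ be an endomorphism of $H^d(X)$, extended by zero to $H^*(X)$, and let
$c\in H^d(X)\otimes H^d(X)$ be its class.
\begin{enumerate}
\item[(a)] $(-1)^d\langle c,c\rangle=\Tr(u'u)$.
\item[(b)] If $u\circ L=0$ and $L\circ u=0$, then $c\in P^{2d}(X\times X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $c=\sum a_s\otimes b_s$. Then $u(x)=\sum\langle x,a_s\rangle b_s$ and
$u'(y)=\sum\langle b_s,y\rangle a_s$, and so
\[
\Tr(u'u)=\sum_{s,t}\langle a_s,a_t\rangle\langle b_s,b_t\rangle .
\]
As $(a_s\otimes b_s)(a_t\otimes b_t)=(-1)^d\,a_sa_t\otimes b_sb_t$, this proves
(a). The classes $(\xi\otimes1)c$ and $(1\otimes\xi)c$ are those of $u\circ L$
and $L\circ u$. In (b) they both vanish, and so the polarization
$\xi\otimes1+1\otimes\xi$ kills $c$.
\end{proof}

\subsection*{Real forms of isometries}

\begin{lemma}\label{real}
Let $P$ be a finite-dimensional complex vector space with a nondegenerate
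bilinear form $\psi$. Let $g$ be a semisimple isometry of $P$ whose eigenvalues
have absolute value $1$.
\begin{enumerate}
\item[(a)] If $\psi$ is symmetric, then $P$ has a $g$-stable real form on which
$\psi$ is real and positive definite.
\item[(b)] If $\psi$ is alternating, then $P$ has a real form that is an
orthogonal sum of $g$-stable planes, each having a basis $x,y$ with
$\psi(x,y)=1$ in which $g$ is a rotation.
\end{enumerate}
\end{lemma}

\begin{proof}
The form puts the eigenspaces for $\lambda$ and $\lambda^{-1}$ in duality.
Therefore $P$ is an orthogonal sum of planes $\C e\oplus\C f$, with
\[
ge=\lambda e,\quad gf=\bar\lambda f,\quad \psi(e,e)=\psi(f,f)=0,\quad
\psi(e,f)=1,
\]
and, in case (a), of nondegenerate lines on which $g=\pm1$. In such a line,
take the real span of a vector $x$ with $\psi(x,x)=1$. In such a plane, put
\[
x=z(e+f),\qquad y=z\sqrt{-1}\,(e-f),\qquad z\in\C^\times .
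\]
The matrix of $g$ in this basis is a real rotation. In case (a),
$\psi(x,x)=\psi(y,y)=2z^2$ and $\psi(x,y)=0$. In case (b),
$\psi(x,y)=-2\sqrt{-1}\,z^2$. Choose $z$ so that the nonzero values equal $1$,
and take the real span of $x$ and $y$.
\end{proof}

\section{Proof of Theorem \ref{A}}

\begin{proposition}\label{key}
Let $X$ be a polarized variety of dimension $d\ge1$ over $\F_q$ for which
$\mathrm{SS}^{d-2}(X)$ holds. There is a Frobenius class
$c\in P^{2d}(X\times X)$ with $\langle c,c\rangle=0$, which is zero if and only
if $\mathrm{SS}^d(X)$ holds.
\end{proposition}

\begin{proof}
Let $m(t)\in\Q[t]$ be the product of the distinct monic irreducible factors of
$f_d(t)$, and let $u$ be the endomorphism $m(\pi)$ of $H^d(X)$. Then $u$ is
nilpotent, and it is zero exactly when $\mathrm{SS}^d(X)$ holds. Extend $u$ by
zero, and let $c$ be its class.

By (RH), $f_d$ is prime to $\prod_{i\ne d}f_i$. Choose $R\in\Q[t]$ with
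\[
R\equiv m \pmod{f_d},\qquad R\equiv0\pmod{\textstyle\prod_{i\ne d}f_i}.
\]
Then $R(\pi)=u$ on all of $H^*(X)$, and so $c$ is a Frobenius class.

The decomposition $H^d(X)=P^d(X)\oplus LH^{d-2}(X)$ is stable under $\pi$. By
the hypothesis and (\ref{rel}), $\pi$ is semisimple on the second summand. Its
eigenvalues there are roots of $m$, and so $u$ kills that summand. Thus
$u\circ L=0$. It also follows that the image of $u$ lies in $P^d(X)$, and so
$L\circ u=0$. By \ref{corr}(b), $c$ is primitive.

Finally, $u'=m(q^d\pi^{-1})$ commutes with the nilpotent endomorphism $u$.
Hence $u'u$ is nilpotent, and $\langle c,c\rangle=0$ by \ref{corr}(a).
\end{proof}

By Bertini's theorem, after a finite extension of the base field there is a
chain of smooth linear sections
\[
X=X_d\supset X_{d-1}\supset\dots\supset X_1,\qquad \dim X_j=j.
\]
They are geometrically connected.

\begin{theorem}\label{local}
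Let $0\le i\le d$. Assume that, for each $j$ with $1\le j\le i$ and
$j\equiv i\pmod 2$, there is no nonzero Frobenius class of self-intersection
$0$ in $P^{2j}(X_j\times X_j)$. Then $\mathrm{SS}^i(X)$ and
$\mathrm{SS}^{2d-i}(X)$ hold.
\end{theorem}

\begin{proof}
We argue by induction on $i$, for all polarized varieties and chains at once.
When $i=0$, the two spaces are lines. Let $i\ge1$. The statement
$\mathrm{SS}^{i-2}(X_i)$ is empty if $i=1$, and otherwise it follows from the
induction hypothesis applied to $X_i\supset\dots\supset X_1$. Hence Proposition
\ref{key} applies to $X_i$. The class it provides is zero by our assumption for
$j=i$, and so $\mathrm{SS}^i(X_i)$ holds. Now use Lemma \ref{restrict}.
\end{proof}

Frobenius classes are algebraic, so $\mathrm{Hdg}^j(X_j\times X_j)$ implies the
assumption for $j$. This proves Theorem \ref{A}.

\section{Proof of Theorem \ref{B}}

The implication (b)$\Rightarrow$(c) is immediate, and (c)$\Rightarrow$(a)
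follows from Theorem \ref{local}. The remaining implication holds for each
variety separately.

\begin{theorem}\label{converse}
Let $X$ be a polarized variety of dimension $d$ over $\F_q$ such that $\pi$ acts
semisimply on $H^*(X)$. For every nonzero Frobenius class
$x\in P^{2r}(X^n)$,
\[
(-1)^r\langle L^{nd-2r}x,x\rangle>0 .
\]
\end{theorem}

\begin{proof}
The number in question is rational, and so we may compute it after extending
scalars along an embedding $Q\to\C$. We shall compare $H^*(X)\otimes\C$, as a
graded vector space with its operator $L$ and its pairing, with the cohomology
of some complex varieties. Let $E$ be a complex elliptic curve, and let $C$
denote the Weil operator of Hodge theory.

For $i\le d$, put $a=\lfloor i/2\rfloor$ and
\[
\psi_i(v,w)=(-1)^a\langle L^{d-i}v,w\rangle,\qquad v,w\in P^i(X)\otimes\C .
\]
This form is nondegenerate and $(-1)^i$-symmetric. By (\ref{rel}) and (RH),
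Lemma \ref{real} applies to the isometry $q^{-i/2}\pi$. It gives a $\pi$-stable
real form $P^i_\R$ of $P^i(X)\otimes\C$. Since $\psi_0(1,1)=\deg X>0$, we can
take $P^0_\R=\R\cdot1$. By (\ref{lef}), the space
$V=\bigoplus L^jP^i_\R$ is a real form of $H^*(X)\otimes\C$. It contains $1$,
it is stable under $L$ and $\pi$, and the pairing is real on it.

When $i$ is even, choose an orthonormal basis of $P^i_\R$. When $i$ is odd,
identify each plane in \ref{real}(b) with $H^1(E,\R)$ so that $\psi_i$ becomes
the cup product and $C$ becomes a rotation through a right angle. This writes
$V$ as an orthogonal sum of $L$-stable subspaces, each identified with
\begin{equation}\label{pieces}
H^*(\mathbb{P}^{d-i},\R)\quad(i\text{ even})\qquad\text{or}\qquad
H^1(E,\R)\otimes H^*(\mathbb{P}^{d-i},\R)\quad(i\text{ odd}).
\end{equation}
In these identifications $L$ corresponds to multiplication by a K\"ahler class.
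The degrees in $V$ exceed those in (\ref{pieces}) by $2a$, and the pairings
differ by the factor $(-1)^a$.

Transport the Weil operators to an operator $C$ on $V$. It is the identity in
even degrees, and it acts by a rotation on each of the chosen planes. Thus $C$
preserves the pairing, fixes $1$, and commutes with $L$ and $\pi$. It follows
that each $\gamma_m$ lies in $V\otimes V$ and is fixed by $C\otimes C$.
Consequently $x$ lies in $V^{\otimes n}$ and is fixed by $C^{\otimes n}$.

The space $V^{\otimes n}$ is the orthogonal sum of the tensor products $W$ of
$n$ of the subspaces (\ref{pieces}). Each $W$ is stable under $L$ and
$C^{\otimes n}$. It is identified with a subspace of $H^*(Z,\R)$, where $Z$ is
a product of projective spaces and copies of $E$. If $b$ is the sum of the
integers $a$ attached to the factors, then $\dim Z=nd-2b$, the degrees differ
by $2b$, and the pairings differ by $(-1)^b$. No further signs occur, because
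the shifts in degree are even.

Let $x_W\in H^{2(r-b)}(Z,\R)$ be the component of $x$ in $W$. It is fixed by
the Weil operator. It is primitive because it is killed by $L^{nd-2r+1}$ and
$\dim Z-2(r-b)=nd-2r$. The Hodge--Riemann relations for $Z$ therefore give
\[
(-1)^r\langle L^{nd-2r}x_W,x_W\rangle
=(-1)^{r-b}\int_Z L^{nd-2r}x_W\cdot Cx_W>0
\]
whenever $x_W\ne0$. Summing over $W$ completes the proof.
\end{proof}

\section{Examples and applications}

\subsection*{Low degrees}

\begin{example}
For $j=1$, the assumption in Theorem \ref{local} holds by the Hodge index
theorem. Hence the statement $\mathrm{Hdg}^2(S\times S)$ for all surfaces $S$
implies $\mathrm{SS}^2(X)$ for varieties $X$ of every dimension. Similarly,
$\mathrm{Hdg}^3(T\times T)$ for all threefolds $T$ implies $\mathrm{SS}^3(X)$
for all $X$. The first statement is also accessible by the classical argument,
since the conjecture of Lefschetz type is known for surfaces. The second is
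not, since that conjecture is open for threefolds.
\end{example}

\subsection*{Other varieties and other fields}

From here on, $H$ is $l$-adic cohomology with $l\ne p$.

\begin{corollary}\label{cons}
Assume the standard conjecture of Hodge type for $H$ over $\overline{\F}_p$.
\begin{enumerate}
\item[(a)] For every separated scheme $U$ of finite type over $\F_q$, Frobenius
acts semisimply on $H^i(U)$ and on $H^i_c(U)$.
\item[(b)] For every variety $X$ over a local field with residue field $\F_q$,
every lift of Frobenius acts semisimply on $H^i(X)$.
\item[(c)] For every variety $X$ over a finitely generated field $K$ of
characteristic $p$, the absolute Galois group of $K$ acts semisimply on
$H^i(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The passage from the conclusion of Theorem \ref{A} to these statements is well
known, and we recall it. In each case we may make a finite extension of the
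base field.

For (a) and (b), it suffices to find a stable filtration whose graded pieces
are pure of distinct weights, each being a subquotient of a sum of Tate twists
of cohomology groups of smooth projective varieties over a finite field.
Indeed, Frobenius is then semisimple on each piece by Theorem \ref{A}, and
different pieces have no eigenvalue in common. In (a), the weight spectral
sequence provides such a filtration. It is constructed from proper
hypercoverings as in Deligne (1974b), with the alterations of de Jong (1996) in
place of resolutions. In (b), de Jong's theorem embeds $H^i(X)$ in the
cohomology of the generic fibre of a projective strictly semistable scheme, and
the spectral sequence of Rapoport and Zink (1982) provides the filtration there.

For (c), compare Fu (2001). Extend $X$ to a smooth projective family over a
smooth geometrically connected $\F_q$-scheme $B$ having a rational point $b$.
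Let $G$ and $G_0$ be the Zariski closures of the images of the arithmetic and
geometric fundamental groups of $B$ acting on $H^i(X)$. The identity component
of $G_0$ is reductive (Deligne 1980, 3.4.1). The Frobenius element at $b$
generates a dense subgroup of $G/G_0$, and it is semisimple by Theorem \ref{A}.
Thus $G/G_0$ is of multiplicative type. The identity component of $G$ is
therefore reductive, and its representations are semisimple.
\end{proof}

\subsection*{The Tate conjecture}

\begin{corollary}
Assume the standard conjecture of Hodge type for $H$ over $\overline{\F}_p$.
Let $X$ be a variety of dimension $d$ over $\F_q$, and let $r\le d/2$. Suppose
that the classes of the cycles defined over $\F_q$ span
$\Ker(\pi-q^r\mid H^{2r}(X))$. Then the order of the pole of $Z(X,t)$ at
$t=q^{-r}$ is the rank of the group of these cycles modulo numerical
equivalence.
\end{corollary}

\begin{proof}
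On applying $L^{d-2r}$, we see that cycles over $\F_q$ also span
$\Ker(\pi-q^{d-r}\mid H^{2d-2r}(X))$. By Theorem \ref{A}, the two kernels are
the full generalized eigenspaces, and so by (\ref{rel}) they are dual under the
Poincar\'e pairing. The rank of the intersection pairing on the cycles is
therefore the multiplicity of $q^r$ as a root of $f_{2r}$. By (RH), this is the
order of the pole. (The argument is that of Tate 1994, \S2.)
\end{proof}

\end{document}
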